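\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=24mm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{main}{Main theorem}
\newtheorem*{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\g{\mathfrak{g}}
\newcommand\h{\mathfrak{h}}
\newcommand\n{\mathfrak{n}}
\newcommand\spl{\mathfrak{sp}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\GL{\operatorname{GL}}
\numberwithin{equation}{section}

\title[Topological conjugacy of algebraically integrable systems]{Topological conjugacy of algebraically integrable systems and isogenies of their complex tori}
\author{Claude}
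\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Liouville tori of an algebraically completely integrable system complexify to abelian varieties. We show that these abelian varieties are determined by the topological dynamics. Suppose that the system has maximal variation and satisfies R\"ussmann's condition. On all but finitely many energy levels, any homeomorphism which conjugates its flow on an open set of tori to that of another algebraically integrable system comes from an algebraic family of isogenies. The hypotheses hold as soon as the system has one non-degenerate complex equilibrium, and the Birkhoff normal form at this point also determines the system up to isogeny. Degenerations of spectral curves thus become invariants of topological conjugacy. We use them to classify the Neumann systems on $S^n$, $n\ge3$, and to distinguish the Kovalevskaya top from the Neumann system on $S^2$.
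\end{abstract}

\maketitle

\section{Introduction}

Many integrable systems of mechanics are solved by theta functions. Examples are the Kovalevskaya top, the Neumann system and the multidimensional rigid body. Their complex invariant manifolds map to abelian varieties, on which the flows become linear. Such systems are called algebraically completely integrable, or a.c.i.~\cite{AMV}.

A basic problem is to decide when two such systems have the same dynamics. Two flows are \emph{conjugate} if a homeomorphism carries one to the other and preserves time. Algebraic geometry offers many invariants of an a.c.i.\ system. However, a homeomorphism of real energy levels has no evident relation with the complex tori, so it is not clear that any of them is an invariant of conjugacy.

We first recall what is known for two degrees of freedom. Bolsinov and Fomenko classified integrable flows on three-dimensional energy levels up to orbital equivalence, and found that the Euler top is orbitally equivalent to the geodesic flow on an ellipsoid~\cite{BF}. Orel showed that these two flows are not conjugate~\cite{Or}. These results concern whole energy levels, including their singular leaves. On the algebraic side, Adler and van Moerbeke found birational maps between invariant surfaces of the Kovalevskaya, H\'enon--Heiles and Manakov systems~\cite{AvM88}. To our knowledge, no general result relates the topological and the algebraic equivalences.

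In this paper we prove such a result for any number $n\ge2$ of degrees of freedom. A system has \emph{maximal variation} if its abelian varieties depend on $n$ moduli. It satisfies \emph{R\"ussmann's condition} if the frequency vectors of some family of real tori do not lie in a linear hyperplane.

\begin{main}[cf.~Theorem~\ref{thm:main}]
Let $(M,H)$ be an a.c.i.\ system of maximal variation which satisfies R\"ussmann's condition, and let $(M',H')$ be any a.c.i.\ system. Exclude finitely many energies for each system. Suppose that the flow on an open set of Liouville tori in $\{H=E\}$ is conjugate to the flow on such a set in $\{H'=E'\}$. Then, after shrinking these sets, the induced map between the values of the integrals is algebraic, and it is covered by a family of $\Q$-isogenies which carries one complex flow to the other.
\end{main}

The open set may be arbitrarily small and far from all singular leaves. The conjugacy is not assumed to be differentiable or to preserve any measure. The hypotheses can be checked by linear algebra at a single complex equilibrium (Theorem~\ref{thm:eq}). In this way we verify them for the Neumann system, the Kovalevskaya top and the rigid body in every dimension $d\ge4$. The same method gives the following.

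\begin{introthm}[cf.~Theorem~\ref{thm:bnf}]
An a.c.i.\ system is determined, up to an algebraic change of the integrals and a symplectic isogeny of the associated family of abelian varieties, by its Birkhoff normal form at a non-degenerate equilibrium.
\end{introthm}

Isogenous families degenerate at the same places, so complex singular fibres obstruct real conjugacies. We deduce that two Neumann flows on $S^n$, $n\ge3$, are conjugate on open sets only if their potentials and energies differ by a common constant (Theorem~\ref{thm:neumann}). We also show that the Kovalevskaya top is nowhere conjugate to the Neumann system on $S^2$, and that no system covered by the Main theorem is anywhere conjugate to the geodesic flow on an ellipsoid with distinct axes (Theorems~\ref{thm:kov} and~\ref{thm:jacobi}). In these two statements finitely many energies are again excluded.

The proof rests on the differential Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo~\cite{BCFN} and on the cubic condition of Donagi and Markman~\cite{DM}. Ax--Schanuel theorems were applied to Betti maps of abelian schemes by Andr\'e--Corvaja--Zannier~\cite{ACZ} and Gao~\cite{Ga}, and to Lagrangian fibrations by Bakker~\cite{Ba}. Here they are applied to the frequency maps of two different systems. In Theorem~\ref{thm:kov} we compare spectral curves at the point at infinity of a line in the base, a technique used by Nakamura for the autonomous Painlev\'e-type equations~\cite{Na}.

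\subsubsection*{Contents}
Section~\ref{sec:aci} fixes the notation and determines the monodromy group of an a.c.i.\ system. Section~\ref{sec:conj} contains the proof of the Main theorem. In Section~\ref{sec:deg} we study degenerations of the complex tori and treat the classical systems. The Appendix contains a lemma on Lie algebras and the computations for the two tops.

\section{Algebraically integrable systems and their monodromy}\label{sec:aci}

\subsection{Complex tori and frequencies}
Let $(M,\Omega)$ be a smooth irreducible complex symplectic variety of dimension $2n\ge4$. Let $\mathbf H=(H_1,\dots,H_n)$ be independent regular functions in involution. The Hamiltonian $H$ is a non-constant polynomial in the $H_i$.

\begin{dfn}
The system is \emph{a.c.i.}\ if each component of a general fibre of $\mathbf H$ admits a morphism to an abelian variety which has injective differential and carries the Hamiltonian vector fields $X_{H_i}$ to translation invariant fields.
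\end{dfn}

This includes the usual definition~\cite{AMV}, in which the morphism is an open embedding.

\begin{lem}\label{lem:family}
There are a hypersurface complement $B_0\subset\C^n$, a connected finite \'etale cover $B\to B_0$, and a polarized abelian scheme $A\to B$ of relative dimension $n$ with the following properties.
\begin{enumerate}
\item Over $B_0$, the map $\mathbf H$ factors through a smooth map to $B$ with connected fibres $M_b$.
\item There are an \'etale $B$-morphism $u\colon\mathbf H^{-1}(B_0)\to A$ and an isomorphism $\iota\colon\Lie A\to T^*B$ such that $\iota(u_*X_f)=df$ for functions $f$ on $B$.
\item For every local section $\gamma$ of $H_1(A_b,\Z)\subset\Lie A_b$, the form $\iota(\gamma)$ is closed.
\end{enumerate}
\end{lem}

\begin{proof}
Generic smoothness and Stein factorization give (1). Put $k=\C(B)$. The geometric generic fibre is isomorphic to a very general $M_b$, so it has a morphism as in the definition. The image is open in a translate of an $n$-dimensional abelian subvariety. Consider the induced homomorphism from the Albanese variety. The Lie algebra of its kernel is the annihilator of the 1-forms dual to the $X_{H_i}$. Hence the identity component of the kernel is defined over $k$, and we let $A$ be the quotient by it. The Albanese torsor has a $k$-morphism to the Albanese variety which is geometrically multiplication by a positive integer. Composing these maps and shrinking $B_0$, we obtain (2).

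Integration of $\Omega$ over a family of loops in the fibres gives a closed 1-form on the base, and this form is $\pm\iota(u_*[\text{loop}])$. Since $u_*$ is surjective on rational $H_1$, we obtain (3).
\end{proof}

Let $X=u_*X_H$, a section of $\Lie A$. A \emph{frame} is a set of local flat sections $\gamma_1,\dots,\gamma_n$ of $H_1(A_b,\Q)$ which form a complex basis of $\Lie A_b$. It defines actions $I_j$ and frequencies $\omega_j$ by
\[
dI_j=\iota(\gamma_j),\qquad X=\sum_j\omega_j\gamma_j,\qquad\text{so that }\ \omega_j=\partial H/\partial I_j .
\]
Suppose that the system is defined over $\R$. A \emph{Liouville torus} is a compact component of a real fibre on which $\mathbf H$ has rank $n$. For a torus over $B_0$, a basis of its cycles gives a frame. Then $\omega$ is the usual frequency vector, with angles taken modulo $1$.

\subsection{The monodromy group}
Let $V=H_1(A_b,\C)$, let $\psi$ be the polarization, and let $F$ be the kernel of $V\to\Lie A_b$. Then $V=F\oplus\bar F$. The derivative of $F$ along a tangent vector $v$ is a map $\theta_v\colon F\to\bar F$, which we extend by zero on $\bar F$. Maximal variation means that $v\mapsto\theta_v$ is injective at a general point. Let $\zeta\in\spl(V)$ act by $1$ on $F$ and by $-1$ on $\bar F$. The \emph{monodromy group} $G$ is the identity component of the Zariski closure of the monodromy, and $\g$ is its Lie algebra.

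We use the following facts, valid for any polarized abelian scheme over a smooth variety \cite[\S4]{D1}. The group $G$ is semisimple. The $G$-invariant tensors form constant sub-Hodge structures (theorem of the fixed part). Since $G$ is the stabilizer of these tensors, it follows that $\theta_v\in\g$ and that $\zeta$ normalizes $\g$. Finally, a flat isomorphism of rational Hodge structures on $H_1$ is a \emph{$\Q$-isogeny}, that is, an integer multiple of it is an isogeny of abelian schemes.

For an a.c.i.\ system, $\iota$ and $\psi$ identify $T_bB$ with $F$. By Lemma~\ref{lem:family}\,(3), this identification is locally the differential of a map from $B$ to $V$. The symmetry of second derivatives gives the cubic condition of~\cite{DM}:
\begin{equation}\label{eq:cubic}
\theta_vw=\theta_wv\qquad(v,w\in F).
\end{equation}

\begin{prop}\label{prop:mon}
There is an orthogonal decomposition $V=V_0\oplus V_1\oplus\dots\oplus V_r$ such that $\g=\spl(V_1)\oplus\dots\oplus\spl(V_r)$. Each $V_i$ is stable under $\zeta$ and under complex conjugation.
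\end{prop}

\begin{proof}
The projection of $\theta$ to a $\Q$-simple factor of $\g$ is not identically zero. Otherwise the Hodge metric on this factor would be flat, and the monodromy, which preserves a lattice, would act on it through a finite group. By Lemma~\ref{lem:rankone} in the Appendix, one complex simple ideal of this factor contains an element of rank one. By Galois conjugation, the same holds for every simple ideal $\h$ of $\g$.

A non-zero element of $\h$ acts non-trivially on every non-trivial $\h$-module. Hence $\h V$ is irreducible, and $V=\h V\oplus V^\h$. An irreducible subalgebra of a symplectic Lie algebra which is generated by elements of rank one is the whole algebra \cite[Lemme~5.11]{D2}. So $\h=\spl(\h V)$, and the other ideals kill $\h V$ by Schur's lemma. This gives the decomposition.

Since $\zeta$ normalizes each ideal, it preserves each $V_i$. Complex conjugation permutes the $V_i$. It fixes each of them, because they are $\psi$-orthogonal and the Hodge form is definite.
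\end{proof}

\subsection{Systems of maximal type}
Until the end of Section~\ref{sec:conj}, we replace $B$ by a finite \'etale cover on which the monodromy lies in $G$. The $V_i$ then define flat subbundles, which are algebraic by the regularity of the Gauss--Manin connection. Write $\dim V_i=2n_i$, and decompose $TB=\bigoplus T_i$ and $X=\sum X_i$ accordingly. Then $dH|_{T_i}\ne0$ if and only if $X_i\ne0$. By \eqref{eq:cubic}, $\theta_v|_{V_i}$ depends only on the $T_i$-component of $v$. In particular, maximal variation implies $V_0=0$.

\begin{dfn}
The system is \emph{of maximal type} if it has maximal variation and none of $X_1,\dots,X_r$ vanishes identically.
\end{dfn}

A real system of maximal variation which satisfies R\"ussmann's condition is of maximal type. Indeed, on a real torus $\sum\omega_j\gamma_j$ is the real vector of $V$ which lifts $X$. If $X_i\equiv0$, its $V_i$-component vanishes, because $V_i$ is real. This is a non-trivial linear relation among the $\omega_j$.

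For a system of maximal type, let $B^\circ\subset B$ be the dense Zariski open set where $v\mapsto\theta_v$ is injective and all $X_i$ are non-zero. For $J\subset\{1,\dots,r\}$, put $n_J=\sum_{i\in J}n_i$ and
\[
K_J=\{v\in T_bB\mid dH(v)=0,\ \theta_v|_{V_i}=0\text{ for }i\in J\}.
\]
On $B^\circ$ we have $K_J=\ker dH\cap\bigoplus_{i\notin J}T_i$, and therefore
\begin{equation}\label{eq:K}
\dim K_J=n-n_J-1\quad\text{if }n_J<n,\qquad K_J=0\quad\text{if }n_J=n.
\end{equation}

For any a.c.i.\ system, call $E$ \emph{regular} if it is not a critical value of $H\colon\C^n\to\C$ and every component of $\{H=E\}\subset\C^n$ meets $B_0$. All but finitely many values are regular. For a system of maximal type, call $E$ \emph{admissible} if it is regular, every component of the level in $B$ meets $B^\circ$, and the restriction of $A$ to each component has monodromy group $G$.

\begin{lem}
All but finitely many values are admissible.
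\end{lem}

\begin{proof}
Only the condition on the monodromy needs an argument. After removing finitely many levels, the Stein factorization of $H$ on $B^\circ$ is a topological fibre bundle with connected fibres $Y$. The image of $\pi_1(Y)$ is normal, so the monodromy group over $Y$ is a product of some of the groups $\Sp(V_i)$. If $\Sp(V_i)$ were missing, the theorem of the fixed part would give $\theta_v|_{V_i}=0$ for all $v\in\ker dH$. This contradicts \eqref{eq:K} for $J=\{i\}$.
\end{proof}

\section{Conjugacy and isogeny}\label{sec:conj}

\subsection{An infinitesimal Ax--Schanuel lemma}
Consider an algebraic flat bundle on a smooth irreducible variety $Z$, and let $P$ be its bundle of bases. Over an open set with a flat trivialization, we write points of $P$ as pairs $(z,g)$ with $g\in\GL_m$. These coordinates are only analytic, but the connection form $\Theta=g^{-1}dg$ is algebraic. The next lemma is a form of \cite[Theorem~A]{BCFN}. We include a proof, following their method, since we need this precise statement.

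\begin{lem}\label{lem:AS}
Suppose that the Lie algebra $\n$ of the monodromy group is semisimple. Let $\Gamma$ be a connected complex submanifold of the trivializing open set, Zariski dense in $Z$. Let $W\subset P$ be the Zariski closure of $\Gamma\times\{1\}$. Then for general $z\in\Gamma$ and every $\xi\in\n$, there is $w\in T_zZ$ such that $(w,\xi)$ is tangent to $W$ at $(z,1)$.
\end{lem}

\begin{proof}
Let $W^\circ$ be a smooth dense Zariski open subset of $W$ on which $\Theta|_{TW}$ has constant rank. Locally, the coordinate $g$ maps $W^\circ$ onto a submanifold $\Sigma$, and $\Theta(TW)=g^{-1}T_g\Sigma$ depends only on $g$. This subspace varies algebraically on $W^\circ$ and is constant along $\Gamma\times\{1\}$. So it is a constant subspace $\h$. It is a Lie algebra, because the corresponding left invariant fields are tangent to $\Sigma$ and span its tangent spaces.

Let $L$ be the smallest algebraic group whose Lie algebra contains $\h$, and let $Q$ be the Zariski closure of $W\cdot L$. On $Q$ the form $\Theta$ takes values in $\Lie L$. Since $Q$ is $L$-stable and dominates $Z$, horizontal vectors are tangent to $Q$. Hence $Q$ is locally a product $Z\times Q_0$, where $Q_0$ is a finite union of cosets $gL$ and contains $L$. The monodromy permutes these cosets, so $\n\subset\Lie L$. By Chevalley's theorem \cite[7.9]{Bo}, $[\Lie L,\Lie L]=[\h,\h]$. Therefore $\n=[\n,\n]\subset\h$.
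\end{proof}

\subsection{Families with the same frequencies}
Let $(M,H)$ be of maximal type. Let $Y$ be either $B^\circ$ or a component of an admissible level in $B^\circ$. We compare it with the following data:
\begin{itemize}
\item a smooth irreducible variety $Y'$ with $\dim Y'=\dim Y$, and a regular function $H'$ on it;
\item a polarized abelian scheme $A'\to Y'$ of relative dimension $n$, with homology $V'\supset F'$;
\item an algebraic surjection $q'$ from the homology bundle of $A'$ to a vector bundle of rank $n$, and an algebraic section $X'$ of the latter.
\end{itemize}
We assume that either $\ker q'=F'$, or the monodromy group of $A'$ is $\Sp(V')$. The first case is that of an a.c.i.\ system, and the second is needed only for the ellipsoid. Frames and frequencies are defined as before, by $X'=\sum\omega'_jq'(\gamma'_j)$.

\begin{prop}\label{prop:key}
Take frames $\gamma_j$ and $\gamma'_j$ over simply connected open sets $U\subset Y$ and $U'\subset Y'$. Let $\Gamma\subset U\times U'$ be a connected complex submanifold which projects submersively to both factors, and on which $\omega=\omega'$ and $H=H'$.

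Then the Zariski closure $Z$ of $\Gamma$ is generically finite over $Y$ and over $Y'$, and $\ker q'=F'$. Over a finite cover of a dense open subset of $Z$, there is a $\Q$-isogeny $\beta\colon A\to A'$ with $\beta\gamma_j=\gamma'_j$ and $\beta X=X'$.
\end{prop}

\begin{proof}
We replace $Z$ by its smooth locus. Note that $H=H'$ on $Z$. Let $\n$ be the monodromy Lie algebra of $A\times A'$ over $Z$. It is semisimple, and it surjects onto $\g$ because $Z$ dominates $Y$. Thus
\[
\n=\n_1\oplus\dots\oplus\n_r\oplus\n',
\]
where $\n_i$ maps isomorphically to $\spl(V_i)$ and $\n'$ kills $V$. Put $\chi=\sum\omega_j\gamma_j\in V$ and $\chi'=\sum\omega'_j\gamma'_j\in V'$. The component $\chi_i\in V_i$ lifts $X_i\neq0$. Hence $\chi_i\notin F$ and $\n_i\chi=V_i$.

\emph{Step 1: $Z$ is generically finite over both factors.}
Let $J$ be the set of $i$ such that $\n_i$ acts non-trivially on $V'$. Suppose that $(v,0)$ is tangent to $Z$. The derivative of $F\oplus F'$ along this vector lies in $\n$ and kills $V'$, so it lies in $\bigoplus_{i\notin J}\n_i$. Also $dH(v)=0$. Therefore
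\begin{equation}\label{eq:vert}
(v,0)\in TZ\ \Longrightarrow\ v\in K_J .
\end{equation}

Let $\omega(z,g)$ and $\omega'(z,g)$ be the frequencies computed with $g\gamma_j$ and $g\gamma'_j$ in place of $\gamma_j$ and $\gamma'_j$. They are rational functions on the bundle of pairs of bases of $V$ and $V'$, and they agree on $\Gamma\times\{1\}$. The derivative $\delta_\xi\omega$ at $g=1$ in the direction $\xi$ is determined by
\begin{equation}\label{eq:delta}
\xi\chi+\sum_j(\delta_\xi\omega_j)\gamma_j\in F ,
\end{equation}
and similarly for $\omega'$. By Lemma~\ref{lem:AS}, at a general point of $\Gamma$ there is, for each $\xi\in\n$, a vector $(v,v')\in TZ$ with
\[
d\omega(v)+\delta_\xi\omega=d\omega'(v')+\delta_\xi\omega' .
\]
Subtracting a tangent vector of $\Gamma$, we may assume $v'=0$. Then $v\in K_J$.

Now let $\xi$ run over $\bigoplus_{i\notin J}\n_i$. Then $\delta_\xi\omega'=0$, while by \eqref{eq:delta} the vectors $\delta_\xi\omega$ fill a space of dimension $n-n_J$. Hence $\dim K_J\ge n-n_J$. By \eqref{eq:K}, $J=\{1,\dots,r\}$ and $K_J=0$. Now \eqref{eq:vert} gives $\dim Z\le\dim Y'$. So $Z$ is generically finite over both factors, and $\Gamma$ is open in $Z$.

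\emph{Step 2: the $\n$-modules $V$ and $V'$ are isomorphic.}
The Hodge grading $\zeta$ of $V\oplus V'$ normalizes $\n$. Write $\zeta=\zeta_\n+\zeta_0$, where $\zeta_\n\in\n$ and $\zeta_0$ commutes with $\n$. Both terms are semisimple, and $\zeta_\n$ has a non-zero component in each $\n_i$. Decompose $V'$ into irreducible $\n$-modules on which $\zeta_0$ is scalar. Two different $\n_i$ cannot act non-trivially on the same summand, since $\zeta$ would then have at least three eigenvalues.

By Step~1, each $\n_i$ acts non-trivially on some summand. This summand has dimension at least $2n_i$, with equality only if it is $V_i$. Since $\dim V'=2n$, we get $V'\cong V$ and $\n'=0$. Moreover, $\zeta_0$ acts on each summand of $V$ and of $V'$ by a scalar in the symplectic algebra, so $\zeta_0=0$. Thus every $\n$-isomorphism $V\to V'$ preserves the Hodge decomposition at every point. We use one of them to identify $V'$ with $V$, so that $F'=F$.

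\emph{Step 3: construction of $\beta$.}
Since $\Gamma$ is open in $Z$, the identity $\omega=\omega'$ can be continued along loops in $Z$. Fix $z\in\Gamma$. After clearing denominators, $\omega(z,g)=\omega'(z,g)$ holds for all $g$ in the monodromy, and hence for all $g\in G$. Put $R=\ker q'$ at $z$. Differentiating at $g=1$, we find for $\xi\in\g$ and $a\in\C^n$ that
\begin{equation}\label{eq:impl}
\xi\chi+\sum a_j\gamma_j\in F\ \Longrightarrow\ \xi\chi'+\sum a_j\gamma'_j\in R .
\end{equation}

Let $\chi_i^\perp$ be the $\psi$-orthogonal of $\chi_i$ in $V_i$. Take $a=0$ and $\xi=\psi(x,\cdot)x$ with $x\in\chi_i^\perp$. Then $\psi(x,\chi'_i)x\in R$. If $\chi'_i$ is not a multiple of $\chi_i$, it follows that $\chi_i^\perp\subset R$. This is impossible if $R=F$, because $\chi_i\in\chi_i^\perp\setminus F$. It is also impossible if $A'$ has monodromy group $\Sp(V')$, because then $r=1$ and $2n-1>n$. Hence $\chi'=\beta\chi$ for an operator $\beta$ which is scalar on each $V_i$.

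Since $\g\chi=V$, \eqref{eq:impl} now says that $\beta F\subset R$ and $\gamma'_j-\beta\gamma_j\in R$. So $\beta$ induces an isomorphism $V/F\to V/R$. In both cases we conclude that $\beta$ is invertible and $R=F$. We also get $X'=\beta X$ at $z$, and this equation determines $\beta$.

We may repeat the argument with $g\gamma_j$ and $g\gamma'_j$, for $g\in G$ near $1$, and we obtain the same $\beta$. Thus $g(\gamma'_j-\beta\gamma_j)\in F$ for all such $g$. As $F$ contains no non-zero $G$-submodule, $\gamma'_j=\beta\gamma_j$.

The rational vectors $\gamma_j$ generate $V$ as an $\n$-module, and $\n$ is defined over $\Q$. Hence $\beta\colon V\to V'$ is rational. It is flat over a finite cover of $Z$ and preserves the Hodge decomposition, so it is a $\Q$-isogeny. Finally, $\omega=\omega'$ gives $\beta X=X'$ on $\Gamma$, and hence everywhere.
\end{proof}

\subsection{Topological conjugacy on an energy level}
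By a \emph{region} we mean a non-empty open subset of a real energy level which is a union of Liouville tori.

\begin{thm}\label{thm:main}
Let $(M,H)$ be a real system of maximal type and $E$ an admissible value. Let $(M',H')$ be a real a.c.i.\ system and $E'$ a regular value. Let $\Psi$ be a conjugacy between regions of the two levels. After shrinking the regions, the following hold.
\begin{enumerate}
\item $\Psi$ maps tori onto tori. The graph of the induced map $\kappa$ of the bases lies in an algebraic correspondence $Z$, generically finite over a component of each complex level.
\item Over a finite cover of a dense open subset of $Z$, there is a $\Q$-isogeny $\beta\colon A\to A'$ with $\beta X=X'$ which agrees with $\Psi_*$ on the cycles of the real tori.
\item In angle coordinates matched by $\beta$, the map $\Psi$ is a translation on each torus.
\end{enumerate}
Conversely, suppose that a homeomorphism between two families of real tori is covered by a flat family of $\Q$-isogenies which carries $X$ to $X'$ and identifies the lattices of real cycles. Then the flows are conjugate near each torus.
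\end{thm}

\begin{proof}
Both systems have $n$ degrees of freedom, by invariance of dimension. The tori over $B^\circ$ and over $B'$ form dense open subsets of the regions. So we may assume that the first region is $D\times(\R/\Z)^n$, where $D$ is a real analytic, totally real ball of dimension $n-1$ in a component $Y$ of the level in $B^\circ$, and that its image lies over $B'$.

Non-resonant tori are dense in $D$. Otherwise, by Baire's theorem, a relation $k\cdot\omega=0$ with $k\ne0$ would hold identically. By continuation, $k\cdot\omega(z,g)=0$ for all $g\in G$. This contradicts \eqref{eq:delta}, since $\g\chi=V$.

A non-resonant torus is the closure of an orbit, so $\Psi$ maps it into a Liouville torus. By continuity the same holds for all tori, and by invariance of domain these maps are onto. Thus $\Psi$ induces a continuous injection $\kappa$ of the bases. After shrinking $D$, it is a homeomorphism onto a totally real manifold $D'$ of dimension $n-1$ in a component $Y'$ of the second level. Use $\Psi_*$ to match the bases of cycles. On each torus, $\Psi$ then lifts to the identity plus a periodic map, and so $\omega'\circ\kappa=\omega$. The periodic map is invariant under the flow. It is therefore constant on non-resonant tori, and by continuity on all tori.

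The complex analytic set $\{\omega=\omega'\}\subset U\times U'$ contains the graph of $\kappa$. Partition it into countably many connected, locally closed complex submanifolds on which both projections have constant rank. If one projection of a stratum is not submersive, its image meets $D$ or $D'$ in a meagre set. By Baire's theorem, some stratum $\Gamma$ with two submersive projections contains a non-meagre part of the graph. Being locally closed, it contains an open part of the graph. Proposition~\ref{prop:key}, with the constant $E$ as the function on $Y'$, now gives (1) and (2). Assertion (3) was shown above.

For the converse, the hypothesis says that $\omega'\circ\kappa=\omega$ in suitable bases of cycles. The identity map in angle coordinates is then a conjugacy.
\end{proof}

\begin{rem}
It is essential that $\Psi$ preserves time. If the ratios of the frequencies are local coordinates on each of two levels, these levels always contain orbitally equivalent regions, since $\GL_n(\Z)$ has dense orbits in $\R\mathbb P^{n-1}$. Some hypothesis on the variation is also needed. For every real abelian variety $A_0$ of dimension $n$, the Hamiltonian $\sum I_j^2$ on $T^*A_0$ defines the same real flow on each component.
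\end{rem}

\section{Degeneration of the complex tori}\label{sec:deg}

\subsection{Non-degenerate equilibria}
We call a complex point of $M$ a \emph{non-degenerate equilibrium} if all $dH_i$ vanish there, the Hessians of the $H_i$ span a Cartan subalgebra of $\spl_{2n}(\C)$, and the Hessian of $H$ is non-degenerate. By Vey's theorem~\cite{Ve}, there are holomorphic Darboux coordinates $x_j,y_j$ near such a point in which the $H_i$ are functions of $s_j=x_jy_j$. The resulting expression $H=h(s)$ is the Birkhoff normal form. All the derivatives $\partial h/\partial s_j$ are non-zero at $0$.

The next proof uses the logarithmic behaviour of periods at a singular fibre. Compare Zung~\cite{Zu} for real hyperbolic fibres and Hwang--Oguiso~\cite{HO} for stable Lagrangian fibrations. We make no assumption on the rest of the singular fibre.

\begin{thm}\label{thm:eq}
An a.c.i.\ system with a non-degenerate equilibrium is of maximal type.
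\end{thm}

\begin{proof}
We use the original base $B$ of Lemma~\ref{lem:family}. Let $N$ be a polydisc $|x_j|,|y_j|<\varepsilon$, and let $D$ be a much smaller polydisc in the variables $s_j$. Let $\Delta\subset D$ be the union of the coordinate hyperplanes and the preimage of $\C^n\setminus B_0$. For $s\notin\Delta$, the level $N_s$ is a product of annuli, so it lies in a single fibre $M_b$. This defines a locally biholomorphic map $D\setminus\Delta\to B$. The circles in the annuli give a single-valued frame with $\iota(\gamma_j)=2\pi i\,ds_j$.

The pull-back by $u$ of a polarizing line bundle extends to $M$, and is topologically trivial on $N$. Hence $\psi(\gamma_j,\gamma_k)=0$. Complete the frame to a rational symplectic basis by vectors $\delta_j$, and write $\delta_j=\sum_k\tau_{jk}\gamma_k$ in $\Lie A$. With the usual choice of sign, $\tau$ is symmetric and $\operatorname{Im}\tau>0$. The monodromy changes $\tau$ by constant rational symmetric matrices. By Lemma~\ref{lem:family}\,(3), $\partial_l\tau_{jk}$ is symmetric in all three indices.

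Let $f=0$ be a local equation of $\Delta$ at a smooth point, and let $\tau\mapsto\tau+S$ be the local monodromy. For an integer vector $m$ with $m^TSm\in\Z$, the function $\exp(2\pi i\,m^T\tau m)$ is single-valued, bounded, and non-zero off $\Delta$. So it is a unit times a non-negative power of $f$. It follows that
\[
\tau=\frac{S}{2\pi i}\log f+\text{holomorphic},\qquad S\ge0 .
\]
The symmetry of $\partial_l\tau_{jk}$ gives $S_{jk}\partial_lf=S_{jl}\partial_kf$ on $f=0$. Hence, if $S\ne0$, then $S=vv^T$ for a real vector $v$, and the component of $\Delta$ is a hyperplane $v\cdot s=\text{const}$. After shrinking $D$, there are finitely many such hyperplanes, and they all pass through $0$.

In the linear coordinates given by the frame, the volume of $A_b$ is a constant times $\det\operatorname{Im}\tau$. The volume of $N_s$ is $\prod_j\frac1{2\pi}\log(\varepsilon^2/|s_j|)$, and the fibres of $u$ have bounded cardinality. So $\det\operatorname{Im}\tau\to\infty$ as $s_j\to0$. Therefore the matrix $S$ of the hyperplane $s_j=0$ is a positive multiple of $e_je_j^T$.

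The form $d\tau-\sum\frac{S}{2\pi i}\,d\log(v\cdot s)$, summed over the hyperplanes, is holomorphic off codimension two and hence on $D$. Consequently the matrix
\[
\sum_ls_l\,\partial_l\tau=\frac1{2\pi i}\sum S+O(|s|)
\]
is invertible for small $s$. If the derivative of $\tau$ along a vector $w$ vanishes, this matrix kills $w$, by the symmetry of $\partial_l\tau_{jk}$. So $w=0$, and the variation is maximal.

Finally, the logarithm of the monodromy around $s_j=0$ is an element of $\g$ of rank one, with image $\C\gamma_j$. So each $\gamma_j$ lies in one of the $V_i$. Every $V_i$ contains some $\gamma_j$, since the frame spans $V/F$. All frequencies $\omega_j=(2\pi i)^{-1}\partial h/\partial s_j$ are non-zero near $0$. Hence all $X_i$ are non-zero.
\end{proof}

\begin{thm}\label{thm:bnf}
Suppose that two a.c.i.\ systems have the same Birkhoff normal form at non-degenerate equilibria. Then, under the identification $s=s'$, the integrals of each system are algebraic functions of those of the other. Over a finite cover of this correspondence, there is generically a $\Q$-isogeny $\beta\colon A\to A'$ with $\iota'\circ\beta=\iota$.
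\end{thm}

\begin{proof}
The first system is of maximal type by Theorem~\ref{thm:eq}. Apply Proposition~\ref{prop:key} with $Y=B^\circ$, $Y'=B'$, the frames of the preceding proof, and a small piece $\Gamma$ of the graph $s=s'$. We have $\iota'(\beta\gamma_j)=2\pi i\,ds_j=\iota(\gamma_j)$, and the $\gamma_j$ span $\Lie A$.
\end{proof}

\subsection{The Neumann system}
Let $a_0<\dots<a_n$, and consider $H=\frac12\sum(y_i^2+a_ix_i^2)$ on $T^*S^n$. We recall its solution from \cite{Mo,Mu}. The functions
\[
G_i=x_i^2+\sum_{j\ne i}\frac{(x_iy_j-x_jy_i)^2}{a_i-a_j}
\]
are in involution, and $\sum G_i=1$, $\sum a_iG_i=2H$. Let $c_1,\dots,c_n$ be the zeros of $\sum G_i/(\lambda-a_i)$, so that $2H=\sum a_i-\sum c_k$. The flows are linear on the Jacobian of the spectral curve
\[
\mu^2=-4\prod_{i=0}^n(\lambda-a_i)\prod_{k=1}^n(\lambda-c_k).
\]
We may take for $B_0$ the set where this curve is smooth. The vector $X$ pairs to $1$ with $\lambda^{n-1}d\lambda/\mu$, and to $0$ with $\lambda^jd\lambda/\mu$ for $j<n-1$. The tori in one real fibre are permuted transitively by the coordinate reflections, which leave the map to the Jacobian invariant.

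At $x=e_0$, $y=0$, the quadratic part of $G_i$ is $x_i^2+y_i^2/(a_i-a_0)$ for $i\ge1$. So this point is a non-degenerate equilibrium, and the system is of maximal type.

\begin{thm}\label{thm:neumann}
Let $n\ge3$. Two Neumann flows with parameters $(a,E)$ and $(a',E')$ have conjugate regions only if $a'_i=a_i+t$ and $E'=E+t/2$ for some $t\in\R$. In this case the two flows coincide.
\end{thm}

\begin{proof}
We use the coordinates $c_k$. The curve is singular on the hyperplanes $c_k=a_i$ and $c_k=c_l$, and has one node at a general point of each. Moving a single branch point already gives the monodromy group $\Sp_{2n}$ \cite[Theorem~10.1.16]{KS}. By Rauch's variational formula, $\theta_{\partial/\partial c_k}$ is a non-zero multiple of $p(c_k)^2$, as a quadratic form on the differentials $p(\lambda)d\lambda/\mu$ with $\deg p<n$. Hence $B^\circ=B$, and $\det\theta_v$ is a non-zero multiple of $\prod_kdc_k(v)$.

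For $n\ge3$, the forms $dc_k$ and $dc_k-dc_l$ $(k<l)$ are non-zero and pairwise non-proportional on a level $\sum c_k=\text{const}$. So a general line in any level meets the singular hyperplanes at distinct finite points. By Zariski's theorem, it carries the whole fundamental group of their complement. Thus every value is admissible, and Theorem~\ref{thm:main} applies.

The isogeny $\beta$ identifies $\theta$ with $\theta'$. Comparing determinants, we find after renumbering that $c'_k=f_k(c_k)$ locally. The relation $\sum dc'_k=0$ shows that the $n$ functions $df_k/dc_k$ are equal on the level. Any two of the $c_k$ are independent there, so these functions equal a constant $\sigma$. Thus $c'_k=\sigma c_k+t_k$.

This affine map preserves the set of divisors with infinite local monodromy, which are the singular hyperplanes. Comparing their directions, we see that all $t_k$ equal one number $t$, and that $\{a'_i\}=\{\sigma a_i+t\}$. So $\lambda'=\sigma\lambda+t$ identifies the spectral curves, and under this identification $X'=\pm\sqrt\sigma\,X$. By Schur's lemma, $\beta$ is multiplication by a rational number $\rho$. Hence $\sigma=\rho^2>0$, and $t$ is real.

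The real map $(x,y)\mapsto(x,\sqrt\sigma\,y)$ now identifies the tori of the two systems. So their real cycles span the same lattice in the homology of the curve. Since $\beta$ maps this lattice onto itself, $\rho=\pm1$ and $\sigma=1$. The formula for $2H$ gives $E'=E+t/2$.
\end{proof}

\subsection{The Kovalevskaya top}
On the symplectic leaf $|\nu|^2=1$, $m\cdot\nu=\ell\in\R$ of $\mathfrak e(3)^*$, the integrals are
\[
H=\tfrac12(m_1^2+m_2^2)+m_3^2+\nu_1,\qquad
K=\bigl(\tfrac12(m_1^2-m_2^2)-\nu_1\bigr)^2+(m_1m_2-\nu_2)^2 .
\]
Kovalevskaya's variables linearize the flows on the level $H=E$, $K=k$ on the Jacobian of
\begin{equation}\label{eq:kov}
\mu^2=\bigl((\lambda-E)^2-k\bigr)\bigl(\lambda((\lambda-E)^2+1-k)-\ell^2\bigr);
\end{equation}
see \cite{Ko,AvM88,BRS}. For each $\ell$ this curve is smooth for general $(E,k)$. By Appendix~\ref{ap:kov}, the system is of maximal type for every real $\ell$.

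\begin{thm}\label{thm:kov}
Let $E$ be admissible for the Kovalevskaya top. Consider a Neumann flow on $S^2$ whose energy satisfies $a_0+a_1+a_2-2E'\ne a_i+a_j$ for all $i,j$. Then the two flows have no conjugate regions.
\end{thm}

\begin{proof}
The toric rank of the stable reduction of a family of abelian varieties is invariant under isogeny and finite base change. By Theorem~\ref{thm:main}, it suffices to show that toric rank two occurs on the completed Kovalevskaya level, but not on the completed Neumann level.

In \eqref{eq:kov}, put $t=(\lambda-E)/\sqrt k$ and let $k\to\infty$. After rescaling $\mu$, the curve tends to $\mu^2=t(t^2-1)^2$. This is a rational curve with two nodes, so the toric rank is two.

On the Neumann level, $c_1+c_2$ is a constant different from all $a_i+a_j$. So a singular curve at a finite point has exactly one node. At infinity, the branch points separate into the two triples $\{a_0,a_1,a_2\}$ and $\{c_1,c_2,\infty\}$, with $c_1/c_2\to-1$. The stable limit is a union of two smooth elliptic curves, and its toric rank is zero.
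\end{proof}

\subsection{Geodesics on an ellipsoid}

\begin{thm}\label{thm:jacobi}
No region in an admissible level of a real system of maximal type is conjugate to a region of the geodesic flow on an ellipsoid with distinct axes.
\end{thm}

\begin{proof}
Let the ellipsoid be $\sum_{i=0}^nx_i^2/a_i=1$. By Jacobi's separation of variables~\cite{Mo}, the actions at energy $h$ are, up to a constant factor, periods of $\sqrt h\,\lambda C(\lambda)\,d\lambda/\mu$ on the curve of genus $n$
\[
\mu^2=-\lambda C(\lambda)\prod_{i=0}^n(\lambda-a_i),\qquad C(\lambda)=\prod_{k=1}^{n-1}(\lambda-c_k).
\]
Let $Y'$ be the space of those $c$ for which the curve is smooth, at fixed $h$, and let $A'$ be the Jacobian. Its monodromy group is $\Sp_{2n}$, again by \cite[Theorem~10.1.16]{KS}. Let $q'$ send a cycle to the differential of its period with respect to $(h,c)$, and put $X'=dh$. These data give the frequencies of the geodesic flow.

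The map $q'$ is the pairing with the span of the forms $\lambda^jd\lambda/\mu$, $1\le j\le n$. The forms with $0\le j<2n$ are a basis of cohomology, and the holomorphic ones are those with $j<n$. So $q'$ has rank $n$ and $\ker q'\ne F'$. On the other hand, the construction of $\Gamma$ in the proof of Theorem~\ref{thm:main} uses only the analytic frequency map of the second system. A conjugacy would therefore contradict Proposition~\ref{prop:key}.
\end{proof}

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{subsection}{0}

\subsection{Elements of rank one}

\begin{lem}\label{lem:rankone}
Suppose that \eqref{eq:cubic} holds, and that $\theta$ has a non-zero projection to a simple ideal $\h$ of $\g$. Then $\h$ contains an element of rank one.
\end{lem}

\begin{proof}
The element $\zeta$ defines a grading $\h=\h^+\oplus\h^0\oplus\h^-$, where $\h^-$ maps $F$ to $\bar F$ and kills $\bar F$. The $\h^0$-module $\h^+$ is generated by a long root vector. So there is a long root vector $f\in\h^+$ whose Killing pairing with some $\theta_v$ is non-zero. Complete it to an $\mathfrak{sl}_2$-triple with $e\in\h^-$. We write $\g^{(k)}$ and $V^{(k)}$ for the eigenspaces of $[e,f]$.

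We have $\g^{(2)}=\C e$, and the bracket $\g^{(1)}\times\g^{(1)}\to\C e$ is non-degenerate. Since $e^2=0$ on $V$,
\[
V=V^{(1)}\oplus V^{(0)}\oplus V^{(-1)},\qquad V^{(-1)}=fV\subset F,\qquad V^{(1)}=eV\subset\bar F .
\]
The rank of $e$ is $\dim V^{(-1)}$. Suppose that it is at least two.

Let $a(v)e$ and $\theta^{(1)}_v$ be the components of $\theta_v$ in $\g^{(2)}$ and $\g^{(1)}$. Here $a$ is a non-zero linear form on $F$, which we extend by zero on $\bar F$. Take the $V^{(1)}$-component of \eqref{eq:cubic}. For $v,w\in V^{(-1)}$ it reads $a(v)ew=a(w)ev$. So $a$ vanishes on $V^{(-1)}$, and is non-zero on $V^{(0)}$. For $v\in V^{(-1)}$ and $w\in F\cap V^{(0)}$ it reads $\theta^{(1)}_vw=a(w)ev$. This formula then holds for all $w\in V^{(0)}$.

For $y\in\g^{(1)}$ and $v,x,x'\in V^{(-1)}$, we obtain
\[
\psi\bigl([\theta^{(1)}_v,y]x,x'\bigr)=a(yx)\,\psi(ev,x')+a(yx')\,\psi(ev,x).
\]
Since $\theta_v^{(1)}\ne0$ for $v\ne0$ and the bracket is non-degenerate, we can choose $y$ with $a\circ y\ne0$ on $V^{(-1)}$. The right-hand side is then an injective linear function of $v$. The left-hand side is always a multiple of the form $\psi(ex,x')$. This contradicts $\dim V^{(-1)}\ge2$.
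\end{proof}

\subsection{An equilibrium of the Kovalevskaya top}\label{ap:kov}
Near $\nu=(-1,0,0)$, $m=(-\ell,0,0)$, we use the coordinates $m_2,m_3,\nu_2,\nu_3$ on the leaf. Put $p=\nu_2^2+\nu_3^2$ and $q=m_2\nu_2+m_3\nu_3$. Both integrals are critical at this point, with quadratic parts
\begin{align*}
H^{(2)}&=\tfrac12(\ell^2+1)p-\ell q+\tfrac12m_2^2+m_3^2,\\
K^{(2)}&=(\ell^2+2)\bigl(\tfrac12(\ell^2-1)p-\ell q-\tfrac12m_2^2\bigr)+(\ell m_2+\nu_2)^2 .
\end{align*}
The linearized equations are
\[
\dot m_2=\ell m_3+\nu_3,\quad\dot m_3=-\nu_2,\quad\dot\nu_2=2m_3-\ell\nu_3,\quad\dot\nu_3=\ell\nu_2-m_2 .
\]
Their eigenvalues $\pm i$ and $\pm i\sqrt{\ell^2+2}$ are distinct and non-zero. So $H^{(2)}$ is non-degenerate, and its centralizer is a Cartan subalgebra containing $K^{(2)}$. The form $K^{(2)}$ is non-zero, since its coefficients of $m_2^2$ and $\nu_3^2$ do not vanish together. It has no term $m_3^2$, so it is independent of $H^{(2)}$. Thus Theorem~\ref{thm:eq} applies for every real $\ell$.

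\subsection{An equilibrium of the multidimensional rigid body}
Let $d\ge4$, and let $a$ and $b$ be diagonal matrices of size $d$. Assume that the $a_i$ are distinct and that no three of the points $(a_i,b_i)$ are collinear. On $\mathfrak{so}(d)$, consider
\[
H=\frac12\sum_{i<j}\frac{b_i-b_j}{a_i-a_j}\,m_{ij}^2 .
\]
The free rigid body is the case $a=b^2$. We show that on a general adjoint orbit this system is of maximal type.

The equation of motion has the Lax form $\frac{d}{dt}(m+\lambda a)=[m+\lambda a,\nabla H+\lambda b]$. The integrals are the coefficients of $P(z;m)=\det(m+\lambda a-\mu)$, where $z=(\lambda,\mu)$~\cite{Ma}. Those which can vary on an orbit belong to the monomials $\lambda^i\mu^j$ with $i\ge1$ and $d-i-j$ positive and even. Their number $n$ is half the dimension of a general orbit.

Take $m_0=\sum_pc_p\,e_{2p-1}\wedge e_{2p}$ with general $c_p$. The tangent space of its orbit consists of the matrices with zero diagonal blocks, so all integrals are critical at $m_0$. The spectral curve of $m_0$ is the union of the conics
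\[
P_p=(\mu-a_{2p-1}\lambda)(\mu-a_{2p}\lambda)+c_p^2=0
\]
and, for odd $d$, the line $\mu=a_d\lambda$. These components meet transversally in $2n$ distinct points. The points lie off $\lambda=0$ and come in pairs $\pm z$.

Let $z$ lie on the components $p<q$. Write the adjugates of the corresponding blocks of $m_0+\lambda a-\mu$ as $v_pw_p^T$ and $v_qw_q^T$, and put $l_z(m)=w_p^Tmv_q$. By skew-symmetry, $w_p(z)$ is proportional to $v_p(-z)$. The matrix $m_0+\lambda a-\mu$ has corank two, so the quadratic part of $P(z;\cdot)$ on the orbit is a non-zero multiple of $l_zl_{-z}$. Up to a non-zero factor, the bracket $\{l_z,l_{-z}\}$ at $m_0$ is
\[
(w_p^Tv_p)(w_q^Tm_0v_q)-(w_q^Tv_q)(w_p^Tm_0v_p)=\pm\lambda\,\frac{\partial(P_p,P_q)}{\partial(\lambda,\mu)}\ne0 .
\]
The forms $l_z$ are pairwise non-proportional, because a point of a conic is determined by the line $\C w_p$. Thus the $n$ commuting forms $l_zl_{-z}$ are semisimple, of rank two and pairwise non-proportional. They span a Cartan subalgebra, and the $l_z$ form a basis of the cotangent space.

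Choose $\alpha_p,\beta_p$ such that $b=\beta_pa+\alpha_p$ on the block $p$. The linearized Lax equation shows that $l_z$ is an eigenvector with eigenvalue $(\beta_q-\beta_p)\mu+(\alpha_q-\alpha_p)\lambda$. This is non-zero for general $c$, by the assumption on collinear points. Hence $m_0$ is a non-degenerate equilibrium.

In particular, the $n$ integrals are independent, and the general spectral curve on the orbit is smooth by Bertini's theorem. The eigenvector map to its Jacobian linearizes the flows~\cite{AvM80}. Two matrices $m+\lambda a$ with the same curve and line bundle are conjugate by a constant matrix~\cite{Be}, which must be diagonal. By skew-symmetry, their entries then differ only by signs. So the eigenvector map has finite fibres. It has constant rank, and is therefore an immersion. Thus the system is a.c.i., and Theorem~\ref{thm:eq} applies.

\end{document}
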